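# Universality and scaling limits of internal aggregation on graphs with sub-Gaussian heat kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that internal DLA, rotor-router aggregation and the divisible sandpile have the same asymptotic shape on every bounded-degree graph with Gaussian or sub-Gaussian heat kernel bounds. No symmetry and no knowledge of the shape is needed. The main new tool is Hölder continuity of the time at which the sandpile fills a vertex.

As applications, we obtain the scaling limits of internal DLA on all generalized Sierpinski carpets and on torsion-free nilpotent groups. On the planar carpet the limits form a one-parameter family, as predicted by Chen, Huss, Sava-Huss and Teplyaev. Under uniform volume growth, a cluster of radius $R$ lies within Hausdorff distance $R^{1/2+o(1)}$ of the sandpile. The exponent $1/2$ is attained on the Sierpinski gasket, which disproves a conjecture of Chen and Kudler-Flam.

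## 1. Introduction

Let $G$ be an infinite connected graph of bounded degree with a source vertex $o$. Write $B(x,r)$ for the closed ball, $V(x,r)=|B(x,r)|$, $|x|=d(o,x)$, and $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$. We consider three growth models.

* In **internal DLA** (IDLA), particles start one after another at $o$. Each performs a simple random walk and settles at the first unoccupied vertex it visits. The cluster of $n$ particles is $A_n$.
* In **rotor-router aggregation**, each vertex instead sends successive particles to its neighbours in a fixed cyclic order. The orders and the initial rotors are arbitrary. The cluster is $A_n^{\rm rot}$.
* The **divisible sandpile** of mass $m$ has odometer $u_m$, the least function $u\ge0$ with $m\delta_o+\Delta u\le1$. Its cluster is $D_m=\{u_m>0\}$. The *filling time* of $x$ is $T(x)=\inf\{m:x\in D_m\}$.

### Previous results

On $\mathbb Z^d$ all three clusters are asymptotically Euclidean balls [LBG, LP1], and the fluctuations of IDLA are at most logarithmic for $d\ge2$ [AG, JLS]. Other shape theorems for IDLA treat particular geometries, such as percolation clusters [S, DLYY], cylinders [BSY] and mated-CRT maps [BG]. On groups of polynomial growth, Blachère [Bl] placed the cluster between two balls of comparable radii.

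On the Sierpinski gasket, Chen, Huss, Sava-Huss and Teplyaev [CHST] proved that IDLA fills graph-metric balls, using the exact solution of the sandpile in [HS]. Rotor-router aggregation was treated in [CK] and multiple sources in [FHKS]. For a cluster of radius $r$, Heizmann [H] bounded the inner error by $r^{1/2}$ and the outer error by $r^{1/2+1/(2\alpha)}\approx r^{0.82}$, up to logarithms, where $\alpha=\log_23$. Chen and Kudler-Flam [CK] conjectured that both errors are $O(\sqrt{\log r})$.

The paper [CHST] ends by asking about the Sierpinski carpet, where no exact solution is available. Its simulations suggest a whole family of scaling limits. To my knowledge, no shape theorem was known there.

### New results

Let $\tau_W$ be the exit time of the random walk from $W$. Our standing hypothesis is the following.

**(H)** There is $\beta\ge2$ such that, uniformly in $x\in G$ and $r\ge1$:

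1. $V(x,2r)\le CV(x,r)$;
2. $E_x\tau_{B(x,r)}\asymp r^\beta$;
3. $\max_{B(x,r)}h\le C\min_{B(x,r)}h$ for every $h\ge0$ that is harmonic in $B(x,2r)$.

By [GT], (H) is equivalent to two-sided sub-Gaussian heat kernel bounds. It holds on gaskets (see [CHST]), on generalized carpets in every dimension [BB], and on groups of polynomial growth [HSC]. Constants $c,C$ depend only on the degree bound and the constants in the hypotheses, and in particular not on $o$.

**Theorem 1 (universality).** *Assume (H). There are $\gamma,\delta>0$ with the following properties.*

*(a) $T(x)\asymp V(o,|x|)$, and if $0<d(x,y)\le|x|/2$ then*
$$|T(x)-T(y)|\le C\,T(x)\,\big(d(x,y)/|x|\big)^\delta .$$

*(b) With probability at least $1-Ce^{-n^\gamma}$,*
$$D_{n-n^{1-\gamma}}\subset A_n\subset D_{n+n^{1-\gamma}}.$$

*(c) The same inclusions hold for $A_n^{\rm rot}$ for all $n\ge C$.*

Thus, almost surely, all three models reach $x$ at time $T(x)+O(T(x)^{1-\gamma})$.

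Next let $K\subset[0,1]^d$ be a generalized Sierpinski carpet in the sense of [BBKT], with length factor $\ell$ and mass factor $N$. The standard planar carpet has $\ell=3$ and $N=8$. Let $K_\infty=\bigcup_k\ell^kK$, with Hausdorff measure $\mu$ normalized by $\mu(K)=1$. The carpet graph has the unit cells of $K_\infty$ as vertices, two being adjacent if their cubes share a face. We identify a cell with its corner nearest the origin, and take $o=0$.

**Theorem 2 (carpets).** *There is a deterministic continuous function $\Theta:K_\infty\to[0,\infty)$ whose sublevel sets $\Lambda_s=\{\Theta\le s\}$ are compact and satisfy $\mu(\Lambda_s)=s$ and $\Lambda_{Ns}=\ell\Lambda_s$. Almost surely, whenever $n_k/N^k\to s\in(0,\infty)$, the three sets*
$$\ell^{-k}A_{n_k},\qquad \ell^{-k}A^{\rm rot}_{n_k},\qquad \ell^{-k}D_{n_k}$$
*converge to $\Lambda_s$ in Hausdorff distance.*

*On the standard planar carpet, with $\alpha=\log_38$, the subsequential limits of $n^{-1/\alpha}A_n$ are exactly the sets $s^{-1/\alpha}\Lambda_s$ with $1\le s<8$. These sets are pairwise distinct.*

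**Theorem 3 (nilpotent groups).** *Let $G$ be a Cayley graph of an infinite, finitely generated, torsion-free nilpotent group with growth degree $Q$. After dilation by $n^{-1/Q}$, the sets $A_n$, $A_n^{\rm rot}$ and $D_n$ converge almost surely in Hausdorff distance to the same deterministic compact subset of the associated Carnot group.*

**Theorem 4 (square-root law).**

*(a) Assume (H) and $V(x,r)\asymp r^\alpha$. With probability at least $1-Ce^{-c\log^2n}$, the Hausdorff distance between $A_n$ and $D_n$ is at most $Cn^{1/(2\alpha)}(\log n)^{4+2\beta}$.*

*(b) On the one-sided or two-sided Sierpinski gasket graph with source at the origin, let $\mathrm{Out}(r)=\max\{|x|:x\in A_{V(o,r)}\}-r$ for $r\in\mathbb N$. Almost surely,*
$$\mathrm{Out}(r)\le r^{1/2}(\log r)^C\ \text{ for all large }r,\qquad \mathrm{Out}(r)\ge c\,r^{1/2}\ \text{ for infinitely many }r.$$

We do not optimize $\gamma$ or $\delta$, and we do not determine the dimension of $\partial\Lambda_s$.

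### Method

The central step is Proposition 9, which shows that the sandpile boundary advances at a definite rate at every point, however rough the graph is. It replaces the explicit computations used in [LBG, CHST].

We also use several known ideas: the ghost particles of [LBG], the shell-crossing argument of [DLYY], harmonic martingales as in [JLS], and the obstacle problem and rotor error term of [LP1, LP2]. Lemmas 7 and 8 are analogues of Caffarelli's nondegeneracy and growth estimates for the obstacle problem. The iteration in Proposition 9 is a form of Widman's hole-filling trick.

## 2. Random walk estimates

We use the continuous-time walk $X$ with generator $\Delta$. Its jump chain is simple random walk, so it generates the same clusters. Let $H_y$ be the hitting time of $y$.

For finite $W$, let $g_W(x,y)$ be the expected time spent at $y$ before $\tau_W$, starting from $x$. Put $e_W(x)=E_x\tau_W=\sum_yg_W(x,y)$. The function $g_W$ is symmetric, and
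$$P_y(H_x<\tau_W)=g_W(y,x)/g_W(x,x).$$
Also $g_W(x,\cdot)$ is $1$-Lipschitz, since a unit current carries at most one unit through any edge. Dynkin's formula reads
$$E_xf(X_{\tau_W})-f(x)=\sum_yg_W(x,y)\Delta f(y).$$

We need three standard consequences of (H). There are $a\in(0,1]$ and an integer $J$ such that, for $1\le r\le R$,
$$c(R/r)^a\le V(x,R)/V(y,r)\le C(R/r)^{1/a}\quad\text{if }d(x,y)\le R,\tag{1}$$
$$\max e_{B(x,r)}\le Cr^\beta,\qquad P_x(\tau_{B(x,r)}>cr^\beta)\ge c,\tag{2}$$
$$g_{B(x,Jr)}(x,y)\ge cr^\beta/V(x,r)\quad\text{for }y\in B(x,r).\tag{3}$$

Here (1) is doubling and reverse doubling. The first bound in (2) follows by enlarging the ball. The second follows from $E_x\tau\le t+Cr^\beta P_x(\tau>t)$.

For (3), recall from [GT] that the $j$-step transition probabilities satisfy
$$p_j(x,y)\le \frac{C}{V(x,j^{1/\beta})}\exp\Big(-c\big(d(x,y)^\beta/j\big)^{1/(\beta-1)}\Big),\tag{4}$$
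with a matching lower bound for $p_j+p_{j+1}$ when $j\ge d(x,y)$. For $r^\beta\le j\le2r^\beta$ the lower bound is at least $c/V(x,r)$. By (4), paths that leave $B(x,Jr)$ contribute at most half of this when $J$ is large. Summing over $j$ gives (3).

**Lemma 5 (crossing).** *There is $c_1>0$ with the following property. Let $w\ge1$, $L>0$, and suppose that either*

*(i) $|W\cap B(y,w)|\le\frac12V(y,w)$ for all $y\in B(x,L)$, or*

*(ii) $\max e_W\le c_1w^\beta$.*

*Then $P_x(\tau_{B(x,L)}\le\tau_W)\le Ce^{-cL/w}$.*

*Proof.* We claim that from any $y\in B(x,L)$, the walk visits $W^c$ strictly before leaving $B(y,Jw)$ with probability at least $c$.

In case (i), the expected time spent in $W^c$ before this exit is at least $cw^\beta$ by (3). By (2), it is at most $Cw^\beta$ times the probability of a visit. In case (ii), combine the second bound in (2) with Markov's inequality for $\tau_W$.

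The first $\lfloor L/(Jw+1)\rfloor$ successive trials of this kind take place inside $B(x,L)$. The strong Markov property finishes the proof. ∎

## 3. Balanced flows

The following notion covers both deterministic models. A *balanced flow of mass $m$* is a finitely supported function $F\ge0$ on directed edges such that:

* $|F(x,y)-F(x,y')|\le1$ for all neighbours $y,y'$ of $x$;
* $\nu(x):=m\delta_o(x)+\sum_{y\sim x}(F(y,x)-F(x,y))$ lies in $[0,1]$;
* $\nu=1$ on $S:=\{f>0\}$, where $f(x):=\max_yF(x,y)$.

Since $\sum\nu=m$, we have $|S|\le m$. The edge-crossing counts of rotor-router aggregation form a balanced flow, with $\nu$ the indicator of $A_n^{\rm rot}$. By the basic properties of the divisible sandpile [LP1, LP2, HS], so does $F(x,y)=u_m(x)$. In that case $f=u_m$, $S=D_m$, and $\nu=\nu_m:=m\delta_o+\Delta u_m$.

**Lemma 6.** *For a balanced flow, a finite set $W$ and $x\in W$,*
$$\Big|E_xf(X_{\tau_W})-f(x)-\sum_yg_W(x,y)(\nu-m\delta_o)(y)\Big|\le C\sqrt{e_W(x)\log(1+|W|)}.$$

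*Proof.* Put $g=g_W(x,\cdot)$ and $\theta(y,z)=F(y,z)-f(y)\in[-1,0]$. Then
$$(\nu-m\delta_o)(y)=\Delta f(y)+\sum_{z\sim y}(\theta(z,y)-\theta(y,z)).$$
By Dynkin's formula and summation by parts, the left side of the lemma is at most $\sum|g(y)-g(z)|$. Here and below, sums run over edges $\{y,z\}$ meeting $W$.

Let $\tilde g=g+1/|W|$. Use the inequality $(p-q)^2/(p+q)\le(p-q)(\log p-\log q)$ and sum by parts:
$$\sum\frac{(g(y)-g(z))^2}{\tilde g(y)+\tilde g(z)}\le\log(1+|W|g(x))\le\log(1+|W|^2).$$
Also $\sum(\tilde g(y)+\tilde g(z))\le C(e_W(x)+1)\le Ce_W(x)$. Apply Cauchy–Schwarz. ∎

**Lemma 7 (nondegeneracy).** *There is $r_0$ such that, for every balanced flow, every $x_0\in S$ and every $r_0\le r<|x_0|$,*
$$M(r):=\max_{B(x_0,r)}f\ge cr^\beta.$$

*Proof.* Let $a_j=|S\cap B(x_0,j)|$. For integers $j<s\le r$, the mass in $B(x_0,j)$ is at most the flow entering that ball. Hence $a_j\le CM(s)(a_{j+1}-a_j)$, and so
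$$\Big(1+\frac1{CM(s)}\Big)^s\le a_s\le Cs^{1/a}.$$
This gives the preliminary bound
$$M(s)\ge cs/\log s\qquad(2\le s\le r).\tag{5}$$

Put $J'=2J+2$. Let $s$ be a large integer with $J's\le r$, and let $x$ maximize $f$ on $B(x_0,s)$. Choose a constant $p$ so large that the bound $Ce^{-cp}$ from Lemma 5 is at most $\frac12J'^{-\beta}$. By (1), there is a constant $\eta>0$ with $\eta V(x,2s)\le\frac12V(y,s/p)$ for all $y\in B(x,s)$.

*Case 1: $|S\cap B(x,2s)|\ge\eta V(x,2s)$.* Lemma 6 with $W=B(x,2Js)$, together with (3), gives
$$M(J's)\ge c\eta s^\beta-C\sqrt{s^\beta\log s}\ge c's^\beta.$$

*Case 2: $|S\cap B(x,2s)|<\eta V(x,2s)$.* Take $W=S\cap B(x,s)$. Then $f(X_{\tau_W})=0$ unless $\tau_{B(x,s)}\le\tau_S$. Lemma 5(i) with $w=s/p$ and Lemma 6 give
$$\tfrac12J'^{-\beta}M(J's)\ge M(s)+e_W(x)-C\sqrt{e_W(x)\log s}\ge M(s)-C\log s\ge\tfrac12M(s),$$
where the last step uses (5).

Thus $M(J's)\ge\min(c's^\beta,J'^\beta M(s))$ for all $s$ above a constant $s_0$. Iterate from $s_0$, where (5) applies. ∎

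## 4. Regularity of the sandpile

Dynkin's formula on $D_m$ gives
$$m\,g_{D_m}(o,x)=u_m(x)+e_{D_m}(x).\tag{6}$$
For $m<m'$, the function $u_{m'}-u_m$ is nonnegative and vanishes off $D_{m'}$. Its Laplacian equals $-(m'-m)\delta_o$ on $D_m$, and is at least this on $D_{m'}$. Therefore
$$(m'-m)\,g_{D_m}(o,\cdot)\le u_{m'}-u_m\le(m'-m)\,g_{D_{m'}}(o,\cdot).\tag{7}$$
In particular $u_m(x)$ is locally Lipschitz in $m$, and $D_m=\{T<m\}$. Define the *depth* $\rho_m(x)=d(x,G\setminus D_m)$.

**Lemma 8.**

*(a) If $|x|>3\rho_m(x)$, then $u_m(x)\le C\rho_m(x)^\beta$.*

*(b) If $x\in D_m$ and $r_0\le r\le|x|/2$, then $D_m\cap B(x,2r)$ contains a ball of radius $cr$.*

*(c) $T(x)\asymp V(o,|x|)$.*

*Proof.* (a) We may assume $\rho=\rho_m(x)\ge1$. Choose $z\notin D_m$ at distance $\rho$ from $x$. Put $W=B(z,2\rho)$ and $h(y)=E_yu_m(X_{\tau_W})$. Since $o\notin W$, we have $0\le h-u_m\le C\rho^\beta$. The Harnack inequality gives $u_m(x)\le h(x)\le Ch(z)\le C\rho^\beta$.

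(b) Lemma 7 gives $y\in B(x,r)$ with $u_m(y)\ge cr^\beta$. By (a), either $\rho_m(y)\ge cr$ or $\rho_m(y)\ge|y|/3\ge r/3$.

(c) We have $T\ge1$ and $T(o)=1$. The lower bound follows from (b), (1) and $|D_m|\le m$. For the upper bound, let $x\ne o$ and $W=B(o,J|x|)$. Then $u_m(x)\ge mg_W(o,x)-e_W(x)$. By (2) and (3), this is positive when $m\ge CV(o,|x|)$. ∎

Let $R(m)$ be the least positive integer $R$ with $V(o,R)\ge m$. For large $m$ we have $m^c\le R(m)\le m$, $R(2m)\asymp R(m)$, and
$$B(o,c_0R(m))\subset D_m\subset B(o,CR(m)).\tag{8}$$

**Proposition 9.** *There is $\delta\in(0,1]$ such that the following holds for all large real $n$, with $R=R(n)$. For every $z\in D_n$ and $0<\varepsilon\le1$,*
$$e_{D_n}(z)\ge cR^\delta\rho_n(z)^{\beta-\delta},\tag{9}$$
$$u_{(1+\varepsilon)n}(z)\ge c\,\varepsilon^{\beta/\delta}R^\beta,\qquad \rho_{(1+\varepsilon)n}(z)\ge c\,\varepsilon^{1/\delta}R.\tag{10}$$

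*Proof.* Write $D=D_n$, $u=u_n$ and $\rho=\rho_n(z)$. Put $\sigma_r=\tau_{D\cap B(z,r)}$ and $I(r)=E_z\sigma_r$. Since $B(z,\rho-1)\subset D$, we have $I(\rho)\ge c\rho^\beta$. This proves (9) if $\rho\ge c_0R/100$.

Otherwise $|z|\ge0.99c_0R$, by (8). Let $\rho\le r\le c_0R/20$. Since $\Delta u=1$ on $D\cap B(z,r)$,
$$I(r)\le u(z)+I(r)=E_zu(X_{\sigma_r}).\tag{11}$$
Suppose that the exit point $y=X_{\sigma_r}$ lies in $D$. Then $d(y,z)\le2r$, $\rho_n(y)\le3r$ and $|y|>9r$. Also $B(y,\rho_n(y)-1)\subset D\cap B(z,5r)$. Lemma 8(a) and the exit time hypothesis give
$$u(y)\le C\rho_n(y)^\beta\le CE_y\sigma_{5r}.$$
If $y\notin D$, then $u(y)=0$. So (11) and the strong Markov property yield
$$I(r)\le C\big(I(5r)-I(r)\big),\qquad\text{that is,}\qquad I(5r)\ge(1+c)I(r).$$
Iterating from $r=\rho$ up to $r\asymp R$ gives $e_D(z)\ge c(R/\rho)^\delta\rho^\beta$. This is (9).

For (10), let $\phi(m)=u_m(z)>0$ for $n\le m\le2n$. If $|z|\le3\rho_m(z)$, then $\rho_m(z)\ge c_0R/4$ by (8). Together with Lemma 8(a), this shows that in all cases
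$$\rho_m(z)^\beta\ge c\min(\phi(m),R^\beta).\tag{12}$$
By (7), (6), (9) and (12), for almost every $m$ with $\phi(m)\le R^\beta$,
$$\phi'(m)\ge g_{D_m}(o,z)\ge\frac{e_{D_m}(z)}m\ge\frac{cR^\delta}{n}\,\phi(m)^{1-\delta/\beta}.$$
Thus $\phi^{\delta/\beta}$ increases at rate at least $cR^\delta/n$ until it reaches $R^\delta$. This gives the first bound in (10), and (12) gives the second. ∎

By (10), for $0<s\le cR$,
$$\{y:d(y,D_n)\le s\}\subset D_{n(1+C(s/R)^\delta)}.\tag{13}$$
The mass $\nu_m$ is supported within distance $1$ of $D_m$. So (13) with $s=1$ also gives
$$n(1-CR^{-\delta})\le|D_n|\le n.\tag{14}$$

## 5. Proof of Theorem 1

**Part (a).** Apply (13) with $n\downarrow T(x)$, so that $R\asymp|x|$. When $|x|$ is large and $d(x,y)/|x|$ is small, this gives
$$T(y)\le T(x)\big(1+C(d(x,y)/|x|)^\delta\big).$$
Now exchange $x$ and $y$. The remaining cases follow from Lemma 8(c).

For the other parts, let $n$ be large and put $R=R(n)$, $\varepsilon=R^{-\delta/8}$ and $m=n/(1+\varepsilon)$.

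**Part (b), inner inclusion.** We recall the ghost construction of [LBG]. Let every particle continue walking after it settles. For $v\in A_n$, let $Z^v$ be the continuation of the particle that settled at $v$. For all other $v$, let $Z^v$ be a fresh walk from $v$. By the strong Markov property, the $Z^v$ are independent random walks.

Fix a finite set $D$ and $z\in D$, and put $h(v)=P_v(H_z<\tau_D)$. Let $M$ be the number of the $n$ full walks that hit $z$ before leaving $D$. Let $\chi_v$ be the indicator that $Z^v$ does so. If $z\notin A_n$, then every walk counted by $M$ settled in $D$ before hitting $z$. Hence
$$z\notin A_n\quad\Longrightarrow\quad M\le\sum_{v\in D\cap A_n}\chi_v.\tag{15}$$

Take $D=D_m$. Then $EM=(1+\varepsilon)mh(o)$, while (6) gives
$$E\sum_{v\in D}\chi_v=\frac{e_D(z)}{g_D(z,z)}\le mh(o).\tag{16}$$
Both $M$ and $\sum_{v\in D}\chi_v$ are sums of independent indicators. Chernoff's bounds give
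$$P(z\notin A_n)\le2\exp(-c\varepsilon^2mh(o)).$$

Since $g_D(z,\cdot)$ is $1$-Lipschitz, $e_D(z)\ge g_D(z,z)^2/2$. By (16) and (9),
$$mh(o)\ge\sqrt{e_D(z)/2}\ge cR^{\delta/2}.$$
A union bound now gives $P(D_m\not\subset A_n)\le2n\exp(-cR^{\delta/4})$.

**Part (b), outer inclusion.** Put $k=n-|D_m|$, so that $k\le C\varepsilon n$ by (14). If $D_m\subset A_n$, then $|A_i\setminus D_m|\le k$ for every $i\le n$.

Let $L=\varepsilon^{a/2}R$ and $w=C'\varepsilon^aR$. By (1) and (8), we can choose $C'$ so that $V(y,w)\ge2k$ whenever $d(y,D_m)\le R$.

Condition on $A_{i-1}$ and suppose that $|A_{i-1}\setminus D_m|\le k$. To settle at distance more than $4L$ from $D_m$, particle $i$ must reach a vertex $x$ at distance $\lceil2L\rceil$ from $D_m$. It must then leave $B(x,L)$ no later than it leaves $A_{i-1}$. The balls $B(y,w)$ with $y\in B(x,L)$ are disjoint from $D_m$. So Lemma 5(i) bounds the probability of this event by $C\exp(-c\varepsilon^{-a/2})$.

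Sum over $i$ and apply (13) with $s=4L$. Since $R\ge n^c$, part (b) follows for small enough $\gamma$.

**Part (c).** Let $f,S,\nu$ belong to the rotor flow of mass $n$, and let $s=\max_{x\in S}d(x,D_n)$. On $W=\{f>u_n\}\subset S$ we have $\nu=1\ge\nu_n$. On $W=\{u_n>f\}\subset D_n$ we have $\nu_n=1\ge\nu$. Both sets lie in $B(o,CR+s)$ and have at most $n$ elements. On each of them, compare Lemma 6 for $f$ with Dynkin's formula for $u_n$. This gives
$$\|f-u_n\|_\infty\le C(R+s)^{\beta/2}\sqrt{\log n}.$$

If $s>r_0+1$, apply Lemma 7 with $r=s-1$ at a point of $S$ farthest from $D_n$. We obtain $cs^\beta\le C(R+s)^{\beta/2}\sqrt{\log n}$. Hence $s\le CR^{1/2}(\log n)^{1/(2\beta)}$. Since $A_n^{\rm rot}$ lies within distance $1$ of $S$, the outer inclusion follows from (13).

For $z\in D_m$, (10) gives $u_n(z)\ge cR^{7\beta/8}>\|f-u_n\|_\infty$. So $D_m\subset S\subset A_n^{\rm rot}$. ∎

## 6. Scaling limits

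We now show that the shape converges as soon as the walk converges up to a constant time change. The constant may depend on the subsequence, which matters for carpets.

Let $(Y,d_Y)$ be a proper metric space with a Radon measure $\mu$ of full support. Let $r_k\to\infty$ and $v_k\asymp V(o,r_k)$. Let $\pi_k:G\to Y$ be maps sending $o$ to a fixed point $\bar o$. We assume the following.

* **(S1)** For each $M$, uniformly over $x,y\in B(o,Mr_k)$,
$$c\,d(x,y)/r_k-o(1)\le d_Y(\pi_kx,\pi_ky)\le C\,d(x,y)/r_k+o(1).$$
The preimage of each bounded set lies in $B(o,O(r_k))$.
* **(S2)** $v_k^{-1}\sum_x\delta_{\pi_kx}\to\mu$ vaguely.
* **(S3)** For each $M$ there are induced subgraphs $G_k\supset B(o,Mr_k)$, a closed set $Y'\supset\bigcup_k\pi_k(G_k)$, and a $\mu$-symmetric Feller semigroup $P_t$ on $Y'$, with this property. Every subsequence has a further subsequence and a constant $\kappa>0$ for which the walks $X^k$ on $G_k$ satisfy
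$$E_{x_k}f\big(\pi_kX^k_{tr_k^\beta}\big)\to P_{\kappa t}f(x)$$
whenever $t>0$, $f\in C_c(Y')$, $x_k\in G_k$ and $\pi_kx_k\to x$.

**Proposition 10.** *Under (H) and (S1)–(S3), there is a continuous proper function $\Theta:Y\to[0,\infty)$ such that $T(x_k)/v_k\to\Theta(x)$ whenever $\pi_kx_k\to x$. It satisfies $\mu(\Theta<s)=\mu(\Theta\le s)=s$. Almost surely, whenever $n_k/v_k\to s>0$, the images under $\pi_k$ of $A_{n_k}$, $A_{n_k}^{\rm rot}$ and $D_{n_k}$ converge to $\{\Theta\le s\}$ in Hausdorff distance.*

*Proof.* **Compactness.** By Theorem 1(a), (1) and (S1), the functions $T/v_k$ are locally bounded and asymptotically equicontinuous. Near $\bar o$ this uses $T(x)\le CV(o,|x|)$. So every subsequence has a further subsequence with a continuous limit $\Theta$, which is proper by Lemma 8(c).

By (14) and (S2), $\mu(\Theta<s)\le s\le\mu(\Theta\le s)$ for all $s>0$. Since $\mu(\Theta\le s)\le\mu(\Theta<s')$ for $s<s'$, both inequalities are equalities.

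**The limiting equation.** Fix $s>0$ and let $O=\{\Theta<s\}$. The image of $\nu_{sv_k}/v_k$ under $\pi_k$ converges to $1_O\mu$. The measures
$$U_k=v_k^{-1}r_k^{-\beta}\sum_xu_{sv_k}(x)\delta_{\pi_kx}$$
have bounded mass, by (6), (8) and (2). Pass to a weak limit $U$, which is supported in $\{\Theta\le s\}$. By (10), for each $s'<s$ the measure $U$ dominates a positive multiple of $\mu$ on $\{\Theta<s'\}$. Hence $\mu|_O\ll U$.

Apply (S3) with $M$ so large that $G_k$ contains $D_{sv_k}$ and its neighbours. Pair the equation $\Delta u_{sv_k}=\nu_{sv_k}-sv_k\delta_o$ with the semigroup of $X^k$ applied to $f\circ\pi_k$, and integrate in time. In the limit we obtain
$$\langle\kappa U,P_tf-f\rangle=\int_0^t\langle1_O\mu-s\delta_{\bar o},P_{t'}f\rangle\,dt'.$$
Both sides are integrals of $f$ against finite signed measures. So the identity holds for all bounded Borel $f$.

**Uniqueness.** Let $\Theta',O',U',\kappa'$ come from another subsequence, and put $\Xi=\kappa U-\kappa'U'$. Subtracting removes the point source:
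$$\langle\Xi,P_tf-f\rangle=\int_0^t\!\!\int(1_O-1_{O'})\,P_{t'}f\,d\mu\,dt'.\tag{17}$$
Choose a compactly supported Borel function $f$ with $|f|\le1$ and $\langle\Xi,f\rangle=\|\Xi\|_{TV}$. Then the left side of (17) is at most $0$.

On $O\setminus\{\Theta'\le s\}$ we have $\Xi=\kappa U$. So $f=1$ there $U$-almost everywhere, and hence $\mu$-almost everywhere. Since level sets are null, $f=1$ almost everywhere on $O\setminus O'$. Likewise $f=-1$ almost everywhere on $O'\setminus O$.

Divide (17) by $t$ and let $t\downarrow0$. Strong continuity of $P_t$ on $L^2(\mu)$ gives $\mu(O\triangle O')=0$. As $s$ is arbitrary and $\mu$ has full support, $\Theta=\Theta'$.

**Hausdorff convergence.** By Theorem 1, every limit point of the rescaled clusters lies in $\{\Theta\le s\}$, and every point of $\{\Theta<s\}$ is a limit of cluster points. It remains to show that $\{\Theta<s\}$ is dense in $\{\Theta\le s\}$.

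Let $\Theta(x)=s$ and let $B$ be a small closed ball around $x$. For every $s'>s$, Lemma 8(b) applied to $D_{s'v_k}$ gives $\mu(B\cap\{\Theta\le s'\})\ge c_B>0$, with $c_B$ independent of $s'$. Let $s'\downarrow s$. Since $\{\Theta=s\}$ is null, $B$ meets $\{\Theta<s\}$. ∎

### Proof of Theorem 2

Take $Y=K_\infty$, $r_k=\ell^k$, $v_k=N^k$ and $\pi_kx=\ell^{-k}x$. Hypothesis (H) is proved in [BB]. Condition (S1) holds because graph distance and Euclidean distance are comparable, and (S2) is immediate.

For (S3), by scaling, it suffices to treat the graphs $G_k$ formed by the cells of $\ell^kK$, with $Y'=K$. Speed up their walks by the factor $\ell^{k\beta}$. We regard functions on $G_k$ as functions on $K$ that are constant on level-$k$ cells. Let $\mathcal E_k$ be the corresponding Dirichlet forms on $L^2(K,\mu)$.

**The uniqueness theorem.** For a level-$j$ cell $S$, let $\varphi_S:K\to S$ be the map that folds $K$ onto $S$ by reflections in the faces of level-$j$ cubes. Put $\Pi_jf=N^{-j}\sum_Sf\circ\varphi_S$. By [BBKT, Theorem 1.2], up to a scalar there is only one nonzero local regular conservative Dirichlet form $\mathcal E$ on $L^2(K,\mu)$ such that, for all $j$:

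1. if $f$ has finite energy, so does $f\circ\varphi_S$;
2. $\mathcal E(g\circ\iota\circ\varphi_{S})=\mathcal E(g\circ\varphi_{S'})$ for every isometry $\iota:S\to S'$ between level-$j$ cells;
3. $\mathcal E(f)=N^{-j}\sum_S\mathcal E(f\circ\varphi_S)$ for every $f$ of finite energy.

For a local regular form with property 1, property 3 is equivalent to the semigroup commuting with $\Pi_j$ [BBKT, Proposition 2.21]. We check these conditions for the limits of our walks, adapting [BBKT, Section 3].

**Subsequential limits.** By the symmetries of the cube, every ball of $G_k$ of radius at most $\ell^k/4$ is isomorphic to a ball of $G$. So (2) and the Harnack inequality hold uniformly at these scales. Repeated use of (2), as in Lemma 5, shows that for small $\eta$
$$\limsup_k\sup_xP_x(\text{the rescaled walk moves distance }\eta\text{ by time }t)\le Ce^{-c\eta t^{-1/\beta}}.\tag{18}$$

Let $\mathcal R^k_\lambda$ be the resolvents, and let $f$ be bounded. On a ball of radius $\eta$, the function $\mathcal R^k_\lambda f$ differs from a bounded harmonic function by $O(\eta^\beta)$. The Harnack inequality gives Hölder continuity of harmonic functions, so the $\mathcal R^k_\lambda f$ are asymptotically equicontinuous. Along a subsequence they converge uniformly to limits $\mathcal R_\lambda f$, for all $f\in C(K)$ and $\lambda>0$. By (18), $\lambda\mathcal R_\lambda f\to f$ uniformly as $\lambda\to\infty$.

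By the Trotter–Kato theorem, the semigroups converge uniformly to a conservative symmetric Feller semigroup. Its form $\mathcal E$ is regular [BBKT, Lemma 2.8], and is local by (18).

The form is also nonzero. Otherwise the generator applied to $\mathcal R_1^kf$, which equals $\mathcal R_1^kf-f$, would tend uniformly to $0$. Dynkin's formula and (2) would then give $E_xf(X^k_\tau)-f(x)\to0$ at the exit time $\tau$ from a small ball around $x$. This is false for $f=|\cdot-x|$.

**Invariance.** Convergence of resolvents implies Mosco convergence $\mathcal E_k\to\mathcal E$ [M]. Let $k\ge j$. The function $f\circ\varphi_S$ has zero gradient on edges between different level-$j$ cells. So $\mathcal E_k(f\circ\varphi_S)$ is $N^j$ times the energy of $f$ inside $S$, and is at most $N^j\mathcal E_k(f)$. Passing to the limit gives property 1.

The functions $f\circ\varphi_S$ form a subspace that does not depend on $S$ and is invariant under the graph Laplacian. The orthogonal projection onto it is $\Pi_j$. Thus $\Pi_j$ commutes with the discrete semigroups, and hence with their limit. This gives property 3.

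It also follows that $\Pi_j$ does not increase $\mathcal E_k$. So $g\circ\varphi_{S'}$ has a recovery sequence of the form $g_k\circ\varphi_{S'}$. Since $\mathcal E_k(g_k\circ\iota\circ\varphi_S)=\mathcal E_k(g_k\circ\varphi_{S'})$, we obtain "$\le$" in property 2. The reverse inequality follows by using $\iota^{-1}$.

All subsequential limits are therefore constant time changes of one semigroup, which proves (S3).

**Conclusion.** Proposition 10 gives the convergence. Replacing $k$ by $k+1$ shows that $\Theta(\ell x)=N\Theta(x)$, and so $\Lambda_{Ns}=\ell\Lambda_s$.

On the planar carpet, write $n=s_n8^{k_n}$ with $1\le s_n<8$. Passing to convergent subsequences of $s_n$ identifies the subsequential limits.

Finally, suppose that $\lambda\Lambda_s=\Lambda_{s'}$. Each $\Lambda_s$ coincides with $K_\infty$ near $0$, and the square holes of $K_\infty$ have side lengths in $3^{\mathbb Z}$. Hence $\lambda=3^j$ for some integer $j$. Comparing measures gives $s'=8^js$, which proves distinctness. ∎

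### Proof of Theorem 3

Hypothesis (H) holds with $\beta=2$ by [HSC]. Identify the Malcev completion of the group, and its graded Carnot group $Y$, with their common underlying vector space. Let $\pi_n$ be dilation by $n^{-1/Q}$, and take $r_n=n^{1/Q}$ and $v_n=n$.

Conditions (S1) and (S2), with $\mu$ a Haar measure, are part of Pansu's description of the asymptotic cone [P]; see also [Br]. By the central limit theorem on nilpotent groups [CR], the rescaled walk started at the identity converges at each fixed time to a symmetric left-invariant diffusion on $Y$. The rescaled group laws converge locally uniformly to the group law of $Y$, so the convergence extends to starting points with $\pi_nx_n\to x$. This is (S3) with $G_n=G$, and Proposition 10 applies. ∎

## 7. Proof of Theorem 4

### Part (a)

Let $R=R(n)\asymp n^{1/\alpha}$ be large, and put
$$\zeta=(\beta-\alpha)_+,\qquad\Phi=R^{(\beta-\zeta)/2},\qquad r=R^{1/2}(\log R)^{4+2\beta}.$$
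Since $\beta-\zeta=\min(\alpha,\beta)\ge1$,
$$r^{\beta-\zeta}\ge\Phi\,(\log R)^{4+2\beta}.\tag{19}$$

Call an event *negligible* if its probability is at most $Ce^{-c\log^2R}$. A union of polynomially many such events is negligible. Choose $\Omega=B(o,CR)$ containing $D_{2n}$ and its neighbours. By Theorem 1, outside a negligible event, $A_n$ contains $B(o,cR)$, and $\Omega$ contains $A_n$ and its neighbours.

For $1\le s\le CR$ and $|x|\ge cR$, we have
$$g_{B(y,s)}(y,y)\le Cs^\zeta\log R,\qquad nP_o(H_x<\tau_\Omega)\le C\Phi^2.\tag{20}$$
To see the first bound, sum (4) up to time $s^\beta$. By (2), the later times contribute at most $Cs^{\beta-\alpha}$. The same argument gives $g_\Omega(o,x)\le CR^{\beta-\alpha}$. So the hitting probability is at most $\min(1,CR^{\beta-\alpha})$, which gives the second bound.

**Step 1: martingales.** For distinct $x,y\in\Omega$ with $|x|,|y|\ge cR$, put
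$$\psi_{xy}=g_\Omega(x,\cdot)-g_\Omega(y,\cdot),\qquad\omega=\psi_{xy}(x)-\psi_{xy}(y).$$
The maximum principle gives $|\psi_{xy}|\le\omega$. The number $\omega$ is the effective resistance between $x$ and $y$ when $\Omega^c$ is wired to a point, and
$$\omega\le C\,d(x,y)^\zeta\log R.$$
For $\alpha\ge\beta$ this follows from (20). For $\alpha<\beta$ it follows from the bound $R_{\rm eff}(x,y)\le Cd(x,y)^{\beta-\alpha}$ of [BCK, Theorem 1.3].

Stop particle $i$ at $\sigma_i=\tau_{A_{i-1}}\wedge H_y\wedge\tau_\Omega$, and set
$$\xi_i=\psi_{xy}(X^i_{\sigma_i})-\psi_{xy}(o)+(\text{time spent at }x\text{ before }\sigma_i).$$
This is the value of a stopped martingale. By Jensen's inequality, its conditional exponential moments only increase if we stop at $H_y\wedge\tau_\Omega$ instead.

With that stopping time, the value has the form $Z-EZ$, where $Z=0$ unless the walk hits $\{x,y\}$ before $\tau_\Omega$. Given such a hit, $|Z|/\omega$ is dominated by one plus a mean-one exponential variable, because $g_{\Omega\setminus\{y\}}(x,x)\le\omega$. By (20),
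$$E\big[e^{\lambda\xi_i/\omega}\mid\text{earlier particles}\big]\le\exp(C\lambda^2\Phi^2/n)\qquad(0\le\lambda\le\tfrac12).$$
Take $\lambda=c\log R/\Phi$. Outside a negligible event, simultaneously for all such pairs,
$$M_{xy}:=\sum_{i\le n}\xi_i\le C\,\Phi\,d(x,y)^\zeta\log^2R.\tag{21}$$

**Step 2: the excess over the sandpile.** Work outside the negligible events above. Let $A=A_n$, $x\in A\setminus D_n$ and $q(y)=P_x(X_{\tau_A}=y)$. Then
$$\psi:=g_A(x,\cdot)=\sum_yq(y)\psi_{xy}.$$
No particle has visited a vertex $y\notin A$. So for these $y$, each $\sigma_i$ is the settling time, and
$$\sum_yq(y)M_{xy}\ge\langle1_A,\psi\rangle-n\psi(o).$$
Also $\langle\nu_n,\psi\rangle-n\psi(o)=\langle u_n,\Delta\psi\rangle\ge0$, because $\Delta\psi\ge0$ off $x$ and $u_n(x)=0$. With (21), this gives
$$\sum_{v\in A}(1-\nu_n(v))\,g_A(x,v)\le C\Phi\log^2R\sum_yq(y)d(x,y)^\zeta\le C\Phi\,g_A(x,x)\log^3R.\tag{22}$$

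The last inequality is immediate if $\zeta=0$. If $\zeta>0$, let $B=B(x,s)$ and apply Dynkin's formula to $g_B(x,x)-g_B(x,\cdot)$ on $A\cap B$. Since $g_B(x,x)\ge e_B(x)/|B|\ge cs^\zeta$, we obtain
$$P_x(\tau_B\le\tau_A)\le\frac{g_A(x,x)}{g_B(x,x)}\le Cs^{-\zeta}g_A(x,x).$$
Summing over dyadic $s\le CR$ proves the last inequality in (22).

**Step 3: $A_n$ is close to $D_n$.** Fix $z\in\Omega$ with $d(z,D_n)>r+1$, and put $W=A\cap B(z,r)$. Then $\nu_n=0$ on $W$. For $x\in W$, (22) gives
$$\frac{e_W(x)}{g_W(x,x)}=\sum_{v\in W}P_v(H_x<\tau_W)\le\sum_{v\in W}P_v(H_x<\tau_A)\le C\Phi\log^3R.$$
By (19) and (20), $\max e_W\le c_1w^\beta$, where $w=Cr/\log^2R$. The same bound then holds for each of the smaller sets $W_i=A_{i-1}\cap B(z,r)$, $i\le n$.

Now condition only on $A_{i-1}$, and suppose that $W_i$ satisfies this bound. To settle at $z$, particle $i$ must reach a vertex $x'$ at distance $\lfloor r/2\rfloor$ from $z$, and then leave $B(x',r/4)$ no later than it leaves $W_i$. By Lemma 5(ii), this event is negligible. Summing over $i$ and $z$ shows that $A_n$ lies within distance $r+1$ of $D_n$, outside a negligible event.

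**Step 4: $D_n$ is close to $A_n$.** Let $z\in D_n$ with $|z|\ge cR$. By Lemma 8(b), there is a ball $B'=B(y,cr)\subset D_n\cap B(z,2r)$. Use the ghost construction with $D=D_n$ and target $y$. If $B'\cap A_n=\emptyset$, then (15) gives $M\le\sum_{v\in D\setminus B'}\chi_v$.

By (20), $EM\le C\Phi^2$. By (16) with $m=n$, the mean of the right side is smaller than $EM$ by at least
$$\sum_{v\in B'}h(v)\ge\frac{e_{B'}(y)}{g_{B'}(y,y)}\ge\frac{c\,r^{\beta-\zeta}}{\log R}\ge\Phi\log R.$$
By Chernoff's bounds, the event $B'\cap A_n=\emptyset$ is negligible. A union bound over $z$ completes part (a). ∎

### Part (b)

On the gasket, the sandpile of mass $V(o,r)$ lies between $B(o,r-1)$ and $B(o,r)$; see [HS] and [CK, Proposition 1.2]. So the upper bound follows from part (a) and the Borel–Cantelli lemma.

For the lower bound, take $r=2^k$, $B=B(o,r)$ and $n=|B|\asymp r^\alpha$. The ball $B$ consists of one or two triangles of side $r$. It is joined to the rest of the graph only at its outer corners, of which there are at most four.

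On one of these triangles, let $h$ be the harmonic extension of the corner values $0$ at $o$ and $\pm1$ at the other two corners. The harmonic extension rule gives the midpoint of a side $2/5$ of each adjacent corner value plus $1/5$ of the opposite one. So $h$ extends consistently to the triangles of side $2^jr$, with corner values $0,\pm5^j$. In the two-sided case, set $h=0$ on the other half of the graph.

By antisymmetry, $h$ is also harmonic at $o$, and $\sum_Bh=0$. We have $|h|\le1$ on $B$ and $|h|\le5$ on $B(o,2r)$. The extension rule shows that $h\ge c$ on a subtriangle of $B(o,r/2)$ of side $r/8$. Hence $\sum_{B(o,r/2)}h^2\ge cn$.

Let $\xi_i$ be the value of $h$ at the point where particle $i$ first leaves $A_{i-1}\cap B(o,2r-1)$. These are martingale differences bounded by $5$. Fix $j$ and condition on $\mathcal F_j=\sigma(A_1,\dots,A_j)$. By Theorem 1, the event
$$\mathcal G=\{B(o,r/2)\subset A_n\subset B(o,2r-1)\}$$
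has conditional probability tending to $1$ as $k\to\infty$. On $\mathcal G$, the $\xi_i$ are exactly the values of $h$ on $A_n$.

For large $k$, the sum $M=\sum_{j<i\le n}\xi_i$ therefore satisfies $E[M^2\mid\mathcal F_j]\ge cn$. Azuma's inequality gives $E[M^4\mid\mathcal F_j]\le Cn^2$. By the Paley–Zygmund inequality, with conditional probability at least $c$, both $\mathcal G$ and $|M|\ge c\sqrt n$ hold. In that case, since $|A_n|=|B|$,
$$c\sqrt n-5j\le\Big|\sum_{A_n}h-\sum_Bh\Big|\le6\,|A_n\setminus B|.$$
Every point of $A_n\setminus B$ is within distance $\mathrm{Out}(r)$ of an outer corner of $B$. So $|A_n\setminus B|\le C\,\mathrm{Out}(r)^\alpha$, and hence $\mathrm{Out}(r)\ge c\sqrt r$ for large $k$.

The constants do not depend on $j$. Thus the event that $\mathrm{Out}(2^k)\ge c2^{k/2}$ infinitely often has conditional probability at least $c$ given every $\mathcal F_j$. By Lévy's zero–one law, it has probability one. ∎
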